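\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,braket,hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\negl}{\operatorname{negl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\bit}{\{0,1\}}
\newcommand{\Mint}{\mathsf{Mint}}
\newcommand{\Ver}{\mathsf{Ver}}
\newcommand{\Learn}{\mathsf{Learn}}
\newcommand{\Copier}{\mathsf{Copy}}
\newcommand{\key}{\mathsf{key}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\inv}{\mathsf{inv}}
\newcommand{\question}[1]{\begin{center}\begin{minipage}{0.8\linewidth}
  \textit{#1}\end{minipage}\end{center}}
\newcommand{\algbox}[2]{\begin{center}\fbox{\begin{minipage}{0.92\linewidth}
  #1 #2\end{minipage}}\end{center}}

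\title{Separating Public-Key Quantum Money from\\
One-Way Functions and Trapdoor Permutations\\[0.5em]
\Large\emph{Superposition queries do not rescue black-box constructions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Public-key quantum money (Aaronson, CCC '09; Aaronson and Christiano,
STOC '12) consists of quantum states that anyone can verify and nobody can
copy. Whether it can be built from one-way functions, or from public-key
encryption, is a long-standing question. The known black-box barriers
(Ananth, Hu, and Yuen, ASIACRYPT '23; Qian and Zhandry, 2026) apply only
when verification makes classical queries to the underlying primitive.

We prove that there is no fully black-box construction of public-key quantum
money from one-way functions, or even from trapdoor permutations. Minting
and verification may make superposition queries, correctness may be
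imperfect, and the reduction may run the counterfeiter coherently and in
reverse. The proof constructs a counterfeiter that copies every publicly
verifiable state but is useless for inverting a random trapdoor permutation.

The same separation follows for quantum lightning, signature tokens,
one-shot signatures, and public-key encryption with unclonable decryption
keys.
\end{abstract}

\tableofcontents

\section{Introduction}

Quantum money is the oldest proposal in quantum cryptography~\cite{Wie83},
and its public-key form is still among the hardest to realize. This paper is
about the assumptions that it needs:

\question{Can banknotes that anyone can verify, and nobody can copy, be
built from the basic primitives of classical cryptography?}

If only the bank verifies, one-way functions suffice~\cite{JLS18}. Public
verification~\cite{Aar09} has so far required much more structure, such as
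hidden-subspace oracles~\cite{AC12}, indistinguishability
obfuscation~\cite{Zha21}, or group actions~\cite{Zha24}. It is not obvious
that this gap is inherent. Quantum communication has already reduced other
apparently stronger primitives, such as oblivious transfer, to one-way
functions~\cite{BCKM21,GLSV21}.

The first negative evidence is due to Ananth, Hu, and Yuen~\cite{AHY23}.
They ruled out black-box constructions from collision-resistant hash
functions, and hence from one-way functions, in which verification makes
only \emph{classical} queries. They left open the case of quantum queries.
Qian and Zhandry~\cite{QZ26} extended the attack from random oracles to
arbitrary oracles, again for classical-query verification.
Zhandry~\cite{Zha25} gave a barrier for evasive obfuscation, under
restrictions on how the mint and the verifier use the obfuscator.

The restriction to classical queries is a serious one. By~\cite{QZ26}, such
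verifiers fail relative to every oracle, so their failure says nothing
specific about the strength of one-way functions. A candidate construction
would have to query in superposition, as the verifier of~\cite{AC12} does,
and these queries cannot simply be recorded without disturbing the banknote.
Superposition queries have recently been handled in impossibility results
for public-key encryption~\cite{CKT26,Coj26}, but those attacks replace a
secret that has a short classical description, which a banknote need not
have. Goldin and Morimae~\cite{GM26}, who study the consequences of
public-key quantum money, still treat its construction from one-way
functions as unresolved. The question that remains is the following.

\question{Is there a black-box construction of public-key quantum money from
one-way functions when verification may make superposition queries?}

We show that no fully black-box construction exists, and that trapdoor
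permutations do not help.

\subsection{Our Results}

Our main result places no restriction on how the scheme queries the
primitive. The definitions are in Section~\ref{sec:bb}.

\begin{theorem}\label{thm:main}
There is no fully black-box construction of public-key quantum money from
one-way functions, from one-way permutations, or from trapdoor permutations.
This holds even if honest banknotes are only required to pass verification
with non-negligible probability, and the reduction has controlled access to
the counterfeiter's unitary and its inverse.
\end{theorem}

The theorem follows from a copier that works for any public test.

\begin{theorem}\label{thm:copier}
Let $\Ver$ be a quantum polynomial-time oracle algorithm that takes
$1^\lambda$, a classical string $s$, and a quantum state, and accepts or
rejects. There are unitaries $\Copier^O_\lambda$, defined for every trapdoor
permutation $O$, with the following properties.
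\begin{enumerate}
\item \textbf{Copying.} For every $O$, $s$, and $\rho$, the two output
registers of $\Copier^O_\lambda(s,\rho)$ are in a state of the form
$\E_\sigma[\sigma\otimes\sigma]$, where
\[
 \E_\sigma\Pr[\Ver^O(1^\lambda,s,\sigma)=1]
 \ge\Pr[\Ver^O(1^\lambda,s,\rho)=1]-\negl(\lambda).
\]
The negligible function depends only on $\Ver$.
\item \textbf{One-wayness.} For every reduction $R$, with probability $1$
over a random trapdoor permutation $O$, the algorithm $R^{O,\Copier^O}$
inverts $O$ with negligible probability. This also holds when the public key
is fixed to $0^n$.
\end{enumerate}
\end{theorem}

Several other unclonable primitives come with a public test.

\begin{theorem}\label{thm:apps}
None of the following has a fully black-box construction from one-way
functions, one-way permutations, or trapdoor permutations: quantum
lightning, publicly verifiable signature tokens, one-shot signatures, and
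public-key encryption with unclonable decryption keys.
\end{theorem}

Our results do not cover collision-resistant hashing, and they do not give a
polynomial-query attack in the random oracle model. We return to both points
in Section~\ref{sec:open}.

\subsection{Technical Overview}

We use the method of breaking oracles~\cite{Sim98,HR04}. The counterfeiter
may be inefficient and may see the entire table of the primitive $O$. We
must show that polynomially many calls to it do not help to invert $O$.

The obvious counterfeiter outputs two copies of the state that the verifier
likes best. This is far too strong. If a banknote with serial number $y$ is
a preimage of $y$, then this counterfeiter inverts the permutation. The
preimage should be released only to someone who already holds it. We
therefore split the counterfeiter into a \emph{learner}, which extracts a
set $F$ of oracle addresses from the banknote using ordinary queries, and an
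inefficient \emph{selector}, whose output barely depends on any single
address outside $F$.

\paragraph{Learning the heavy addresses.}
Let $M$ be the verifier's acceptance operator. We let the banknote evolve
under the Hamiltonian $M$ while coupling it weakly to a probe qubit. Energy
conservation keeps the banknote valid, and the probe gives a slightly biased
bit about a random parity of the address that the verifier would query. From
many such bits we find the heavily queried addresses.

The operator $M$ need not have a spectral gap, so the banknote may drift
among valid states while we measure it. We make no attempt to prevent this.
Our estimates describe the \emph{time average} $\omega$ of the banknote.
This mixed state is valid, and it places little query weight on each address
outside the learned set $F$. All that we need from $\omega$ is that it
exists.

\paragraph{Selecting a state stably.}
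Since $\omega$ has no heavy address outside $F$, it remains valid when many
entries outside $F$ are changed. We define the \emph{robust value} of a
state $\rho$ as
\[
 \varphi_{O,F}(\rho)
 =\min_{O'\,:\ O'=O\text{ on }F}
 \Bigl(\Tr(\rho M_{O'})+\frac{\dist(O,O')}{k}\Bigr),
\]
where $\dist$ counts changed addresses. The robust value of $\omega$ is
high. Moreover, changing one address outside $F$ changes the robust value of
\emph{every} state by at most $1/k$. The selector outputs the state that
maximizes the robust value plus a small multiple of the von Neumann entropy.
This state is nearly as good as $\omega$. Since entropy is strongly concave,
it also moves very little when one address outside $F$ changes.

\paragraph{One-wayness survives.}
We take $k$ slightly superpolynomial. The learner then makes
quasi-polynomially many queries, far too few to invert a random permutation.
The reduction calls the selector only polynomially many times, far too few
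to notice changes of size $k^{-\Omega(1)}$. Thus a call to the selector
counts essentially as a query to the addresses in $F$, even when the
reduction chooses $F$ itself. We finish by moving the trapdoor and the
preimage to random locations, which changes at most four addresses.

\paragraph{Earlier techniques.}
The learner is a form of protective measurement~\cite{AV93}. Using a
verifier to measure a banknote repeatedly goes back to Farhi et
al.~\cite{FGH10}, and Nagaj et al.~\cite{NSBU16} used protective
measurements against Wiesner's scheme. Those attacks use a verifier that
accepts a single state. Finding heavy addresses from random parities follows
Goldreich and Levin~\cite{GL89}. Bitansky, Degwekar, and
Vaikuntanathan~\cite{BDV17} used breaking oracles that are insensitive to
local changes, for problems in $\mathsf{SZK}$. The robust value is a
Lipschitz envelope, in the spirit of Lipschitz extensions in differential
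privacy~\cite{KNRS13}. Stability through regularization is standard in
learning theory~\cite{BE02}, and entropy regularization of quantum states
appears in~\cite{ACHKN18}. The last step adapts Ambainis's adversary
argument~\cite{Amb02}.

\subsection{Open Problems}\label{sec:open}

\paragraph{Collision-resistant hashing.}
Our selector can be used to find collisions. The uniform mixture over all
collisions of a compressing function has no heavy address, so its robust
value is high even for $F=\emptyset$. Thus we remove the classical-query
restriction of~\cite{AHY23} for one-way functions, and extend the barrier to
trapdoor permutations, but the question for collision-resistant hashing
remains open.

\paragraph{Random oracles and relativization.}
The selector is not a query-efficient algorithm, so we do not determine
whether public-key quantum money exists in the random oracle model. It is
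also open whether our separation extends to all relativizing constructions,
in which the scheme may itself call the counterfeiter.

\subsection{Organization}

Section~\ref{sec:prelim} fixes the query model and the notion of a black-box
construction. Part~I develops the learner (Section~\ref{sec:learn}), the
selector (Section~\ref{sec:select}), and an inversion bound that tolerates
the selector (Section~\ref{sec:tame}). Part~II combines them to prove
Theorems~\ref{thm:main} and~\ref{thm:copier}. Part~III proves
Theorem~\ref{thm:apps}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_1$ for
the trace norm, and $\|\cdot\|_2$ for the Frobenius norm. A state is a
density matrix, $S(\rho)=-\Tr(\rho\ln\rho)$ is its entropy, and $\log$ has
base two. We use three standard inequalities.
\begin{itemize}
\item Quantum Pinsker:
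$D(\rho\|\sigma):=\Tr\rho(\ln\rho-\ln\sigma)\ge\frac12\|\rho-\sigma\|_1^2$.
\item Powers--St{\o}rmer~\cite{PS70}:
$\|\sqrt\rho-\sqrt\sigma\|_2^2\le\|\rho-\sigma\|_1$.
\item Azuma--Hoeffding: if $Y_1,\ldots,Y_t\in[-1,1]$ are adapted to a
filtration $(\mathcal H_j)$, then
\[
 \Pr\Bigl[\Bigl|\sum_{j}\bigl(Y_j-\E[Y_j\mid\mathcal H_{j-1}]\bigr)\Bigr|
 \ge u\Bigr]\le2e^{-u^2/(2t)}.
\]
\end{itemize}

\subsection{Quantum Query Model}

A \emph{trapdoor permutation} consists, for each $n\ge1$, of a map
$\key:\bit^n\to\bit^n$, permutations $\ev(pk,\cdot)$ of $\bit^n$ for
$pk\in\bit^n$, and the inverses $\inv(sk,\cdot)=\ev(\key(sk),\cdot)^{-1}$.
To \emph{invert} it is to find $x$ from $pk=\key(sk)$ and $y=\ev(pk,x)$, for
uniform $sk$ and $x$. In a \emph{random} trapdoor permutation, $\key$ and
all the $\ev(pk,\cdot)$ are independent uniformly random permutations, for
every $n$.

It is convenient to group the values of these functions by address. The
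\emph{addresses of level $n$} are the $2^n$ strings $sk$ and the $2^{2n}$
pairs $(pk,x)$. A \emph{table} $O$ assigns an arbitrary function
$O_z:\bit^n\to\bit^{2n}$ to each address $z$ of level $n$. We identify a
trapdoor permutation with the table
\[
 O_{sk}(u)=\key(sk)\,\|\,\inv(sk,u),\qquad
 O_{(pk,x)}(u)=\ev(pk,x)\,\|\,0^n .
\]
Note that the whole function $\inv(sk,\cdot)$ sits at one address, and that
a general table need not be a trapdoor permutation.

A query gate with level bound $h$ is the unitary
\[
 \ket{z,u,v}\longmapsto\ket{z,u,v\oplus O_z(u)},
\]
where $z$ ranges over the addresses of level at most $h$, and an address of
level $n$ uses the first $n$ bits of $u$ and the first $2n$ bits of $v$. We
encode these addresses by strings of length $\ell=2h+2$. Unused strings are
dummy addresses, whose entry is always the zero function. Controlled queries
are allowed. A query to $\key$, $\ev$, or $\inv$ can be simulated by two
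such gates.

\paragraph{Verifiers.}
Let $\Ver$ be a polynomial-time oracle algorithm as in
Theorem~\ref{thm:copier}. After deferring measurements and padding, there is
a polynomial $h=h(\lambda)>\lambda$ such that, for every $s$, the verifier
has the following form. It takes a register of $m\le h$ qubits, appends
ancillas $\ket0$, applies a unitary $V_O$ containing exactly $h$ query gates
with level bound $h$, and accepts according to a projector $\Pi$. This
circuit is defined for every table $O$. We usually suppress $\lambda$ and
$s$.

Let $V_{O,j}$ be the part of $V_O$ before the $j$th query, and let $P_z$
project the address register onto $z$. The \emph{acceptance operator} and
the \emph{query-weight operators} are
\[
 M_O=(I\otimes\bra0)V_O^\dagger\Pi V_O(I\otimes\ket0),\qquad
 Q_{O,z}=\frac1h\sum_{j=1}^h
 (I\otimes\bra0)V_{O,j}^\dagger P_zV_{O,j}(I\otimes\ket0).
\]
They satisfy $0\preceq M_O\preceq I$, $Q_{O,z}\succeq0$, and
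$\sum_{z\in\bit^\ell}Q_{O,z}=I$.

\begin{lemma}[Hybrid argument~\cite{BBBV97}]\label{lem:bbbv}
If $O$ and $O'$ agree outside a set $B$ of addresses, then for every state
$\rho$,
\[
 |\Tr(\rho M_{O'})-\Tr(\rho M_O)|
 \le2h\Bigl(\sum_{z\in B}\Tr(\rho Q_{O,z})\Bigr)^{1/2}.
\]
\end{lemma}
\begin{proof}
Let $\ket\psi$ purify $\rho$, and put $P_B=\sum_{z\in B}P_z$. Replacing the
queries one at a time, starting from the last, gives
\[
 \|(V_{O'}-V_O)\ket{\psi,0}\|\le2\sum_{j=1}^h\|P_BV_{O,j}\ket{\psi,0}\|.
\]
The left side bounds the difference in acceptance probability. Apply
Cauchy--Schwarz to the right side.
\end{proof}

\subsection{Simulating an Observable}

A crude form of Hamiltonian simulation is enough for us.

\begin{lemma}\label{lem:sim}
Let $G=(I\otimes\bra0)V^\dagger CV(I\otimes\ket0)$, where $V$ makes $q$
queries and $C$ is an oracle-independent Hermitian operator with
$\|C\|\le r$. For every $\delta>0$, the unitary $e^{-iG}$ can be applied
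with $2q\lceil2r^2/\delta^2\rceil$ queries, up to trace distance $\delta$ on
every input, including inputs entangled with other registers.
\end{lemma}
\begin{proof}
Put $N=\lceil2r^2/\delta^2\rceil$. Apply $V^\dagger e^{-iC/N}V$ a total of
$N$ times, with fresh ancillas each time. Let $J$ be the block of this
unitary that maps ancilla $\ket0$ to ancilla $\ket0$. Both $J$ and
$e^{-iG/N}$ are contractions within $r^2/(2N^2)$ of $I-iG/N$. Hence
$\|J^N-e^{-iG}\|\le r^2/N$. On a purified input $\ket\psi$, the inner
product of the output with $(e^{-iG}\ket\psi)\ket{0\cdots0}$ therefore has
real part at least $1-r^2/N$. The two vectors are at distance at most
$\sqrt{2r^2/N}\le\delta$.
\end{proof}

\subsection{Quantum Money and Black-Box Constructions}\label{sec:bb}

\begin{definition}[Public-key quantum money]
A scheme consists of quantum polynomial-time algorithms $\Mint$ and $\Ver$.
The algorithm $\Mint(1^\lambda)$ outputs a classical string $s$ and a
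banknote $\rho$. The scheme is \emph{correct} if $\Ver(1^\lambda,s,\rho)$
accepts with non-negligible probability. An adversary \emph{breaks} the
scheme if, given $(s,\rho)$, it outputs two registers that both pass
$\Ver(1^\lambda,s,\cdot)$ with non-negligible probability.
\end{definition}

This is the mini-scheme notion of~\cite{AC12} with a weaker correctness
requirement. A full public-key scheme gives such a scheme by generating keys
and one banknote, and letting $s$ contain the public key and the serial
number. An adversary as above then turns one banknote into two. It is
therefore enough to rule out this notion.

The next definition is the quantum version of a fully black-box
construction; see~\cite{RTV04,HY20}. An \emph{adversary} is a family of
unitaries $A=(A_\lambda)$, not necessarily efficient, with designated input,
output, and zero-initialized work registers.

\begin{definition}[Fully black-box construction]
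A \emph{reduction} is a family of oracle circuits $R=(R_n)$. The circuit
$R_n$ contains $\poly(n)$ oracle gates, each of which is a controlled query
to $O$ or a controlled application of $A_\lambda$ or $A_\lambda^\dagger$
with $\lambda\le\poly(n)$. Its other gates are arbitrary, but do not depend
on $O$. They may act on the adversary's work registers, and they depend on
$A$ only through the sizes of its registers.

A \emph{fully black-box construction} from trapdoor permutations consists of
polynomial-time oracle algorithms for the scheme and a reduction $R$, such
that for every trapdoor permutation $O$:
\begin{enumerate}
\item the scheme instantiated with $O$ is correct;
\item for every adversary $A$ that breaks it, $R^{O,A}$ inverts $O$ with
non-negligible probability.
\end{enumerate}
Constructions from one-way functions or one-way permutations are defined in
the same way, with a length-preserving function or permutation in place of
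$O$.
\end{definition}

\part{Technical Tools}

\section{Learning the Heavy Addresses}\label{sec:learn}

This section extracts a small set of addresses from a single banknote. We
state the guarantee first, and then give the algorithm and its analysis. Fix
a verifier and integers $L,\kappa\ge1$.

\begin{definition}[Light states]
Let $F$ be a set of addresses. A state $\omega$ is \emph{$F$-light} for $O$
if $\Tr(\omega Q_{O,z})\le3/L$ for every $z\notin F$. Let $v_O(F)$ be the
maximum of $\Tr(\omega M_O)$ over $F$-light states $\omega$, or $0$ if there
is no such state.
\end{definition}

\begin{lemma}[Learning]\label{lem:learn}
There is an algorithm $\Learn$ that makes $\poly(h,L,\kappa)$ queries and
outputs a set of at most $L$ addresses, such that for every table $O$, every
$s$, and every state $\rho$,
\[
 \E_{F\leftarrow\Learn^O(s,\rho)}\bigl[v_O(F)\bigr]
 \ge\Tr(\rho M_O)-\frac3\kappa .
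\]
\end{lemma}

\subsection{The Algorithm}

Fix $O$, and write $M=M_O$ and $Q_z=Q_{O,z}$. Set
\[
 \theta=1/L,\qquad t=8(\ell+\kappa)L^4,\qquad\tau=\kappa t .
\]
For $a\in\bit^\ell$, define
\[
 D_a=\sum_z(-1)^{a\cdot z}Q_z,\qquad
 G_a=\tau M\otimes I-\theta D_a\otimes\ket1\!\bra1 .
\]
Here $\|D_a\|\le1$, and $G_a$ acts on the banknote and one probe qubit.

\algbox{$\Learn^O(s,\rho)$:}{
\begin{enumerate}
\item For $j=1,\ldots,t$, using the same banknote register throughout:
 \begin{enumerate}
 \item Sample $a_j\in\bit^\ell$ uniformly, and prepare a probe in the state
 $\ket+$.
 \item Apply $e^{-iG_{a_j}}$ to the banknote and the probe.
 \item Measure the probe in the basis
 $\{(\ket0+ib\ket1)/\sqrt2:b=\pm1\}$, obtaining $b_j$.
 \end{enumerate}
\item For each $z\in\bit^\ell$, compute
$X_z=\frac1{\theta t}\sum_{j=1}^tb_j(-1)^{a_j\cdot z}$.
\item Output the set $F$ of the $L$ addresses with the largest $X_z$,
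breaking ties lexicographically. If $2^\ell\le L$, output all addresses.
\end{enumerate}}

We implement Step 1(b) by Lemma~\ref{lem:sim}. Let $V$ prepare a uniform
superposition over $c\in\{0,\ldots,h\}$, and then apply $V_O$ if $c=0$ and
$V_{O,c}$ otherwise. This takes $h$ controlled queries. The operator
\[
 C=(h+1)\Bigl(\tau\ket0\!\bra0\otimes\Pi\otimes I
 -\frac\theta h\sum_{c=1}^h\ket c\!\bra c\otimes
 \sum_z(-1)^{a\cdot z}P_z\otimes\ket1\!\bra1\Bigr)
\]
has norm at most $(h+1)\tau$, and the lemma applied to $V$ and $C$ has
$G=G_a$. We use error $\delta=1/(\kappa t)$ in each round. The total number
of queries is $\poly(h,L,\kappa)$. The distribution of $F$ is within total
variation distance $1/\kappa$ of its distribution under exact evolution.

\subsection{Analysis}

\begin{proof}[Proof of Lemma~\ref{lem:learn}]
Since $0\le v_O(F)\le1$, it suffices to analyze exact evolution and prove
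the bound with $2/\kappa$ in place of $3/\kappa$.

Let $\mathcal H_j$ be the history $(a_1,b_1,\ldots,a_j,b_j)$. Let $\rho_j$
be the state of the banknote before round $j$, conditioned on
$\mathcal H_{j-1}$. Define the states
\[
 \omega_j=\int_0^1e^{-iu\tau M}\rho_j\,e^{iu\tau M}\,du,\qquad
 \omega=\frac1t\sum_{j=1}^t\omega_j .
\]
The state $\omega$ depends on the history and is used only in the analysis.
We show that it is valid on average and $F$-light with high probability.

For a fixed $a$, put $U_0=e^{-i\tau M}$ and $U_1=e^{-i(\tau M-\theta D_a)}$.
One round acts on the banknote with Kraus operators
\[
 K_b=\tfrac12(U_0-ibU_1),\qquad b=\pm1 .
\]

\paragraph{Validity.}
We have
$\sum_bK_b^\dagger MK_b=\frac12(U_0^\dagger MU_0+U_1^\dagger MU_1)$. The
unitary $U_0$ commutes with $M$. The unitary $U_1$ commutes with
$\tau M-\theta D_a$, so
\[
 \|U_1^\dagger MU_1-M\|
 =\frac\theta\tau\|U_1^\dagger D_aU_1-D_a\|\le\frac{2\theta}\tau .
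\]
Thus each round lowers $\E\Tr(\rho_jM)$ by at most $\theta/\tau$. Since
$\Tr(\omega_jM)=\Tr(\rho_jM)$,
\begin{equation}\label{eq:valid}
 \E\Tr(\omega M)\ge\Tr(\rho M)-\frac{t\theta}\tau
 \ge\Tr(\rho M)-\frac1\kappa .
\end{equation}

\paragraph{The bias of the probe.}
Write $\operatorname{Im}Y=(Y-Y^\dagger)/(2i)$. Expanding the Kraus operators
gives $\sum_bb\,K_b^\dagger K_b=\operatorname{Im}(U_0^\dagger U_1)$. Put
\[
 Y(u)=e^{iu\tau M}e^{-iu(\tau M-\theta D_a)},\qquad
 D_a(u)=e^{iu\tau M}D_ae^{-iu\tau M}.
\]
Then $Y(0)=I$, $Y(1)=U_0^\dagger U_1$, and $Y'(u)=i\theta D_a(u)Y(u)$. In
particular, $\|Y(u)-I\|\le\theta u$. Integrating the differential equation
gives
\[
 \Bigl\|Y(1)-I-i\theta\int_0^1D_a(u)\,du\Bigr\|\le\frac{\theta^2}2 .
\]
This error does not depend on $\tau$. Taking imaginary parts and the trace
against $\rho_j$, we get
\[
 \bigl|\E[b_j\mid\mathcal H_{j-1},a_j]-\theta\Tr(\omega_jD_{a_j})\bigr|
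 \le\frac{\theta^2}2 .
\]
The state $\omega_j$ does not depend on $a_j$, and
$\E_a[(-1)^{a\cdot z}D_a]=Q_z$. Therefore, for every $z$,
\begin{equation}\label{eq:bias}
 \bigl|\E[b_j(-1)^{a_j\cdot z}\mid\mathcal H_{j-1}]
 -\theta\Tr(\omega_jQ_z)\bigr|\le\frac{\theta^2}2 .
\end{equation}

\paragraph{Lightness.}
Apply Azuma--Hoeffding to the variables $b_j(-1)^{a_j\cdot z}$ with
deviation $t\theta^2/2$, and take a union bound over $z$. Together
with~\eqref{eq:bias}, this shows that
\begin{equation}\label{eq:good}
 |X_z-\Tr(\omega Q_z)|\le\theta\qquad\text{for all }z\in\bit^\ell,
\end{equation}
except with probability at most
\[
 2^{\ell+1}e^{-t\theta^4/8}=2^{\ell+1}e^{-\ell-\kappa}
 \le2e^{-\kappa}\le1/\kappa .
\]

Suppose that~\eqref{eq:good} holds and that some $z\notin F$ has
$\Tr(\omega Q_z)>3\theta$. Then $X_z>2\theta$. Each of the $L$ addresses
$z'\in F$ then has $X_{z'}>2\theta$, and hence $\Tr(\omega Q_{z'})>1/L$.
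This contradicts $\sum_{z'}Q_{z'}=I$. So~\eqref{eq:good} implies that
$\omega$ is $F$-light, and thus $v_O(F)\ge\Tr(\omega M)$.

When~\eqref{eq:good} fails, we still have $v_O(F)\ge0\ge\Tr(\omega M)-1$.
Using~\eqref{eq:valid}, we conclude that
$\E[v_O(F)]\ge\Tr(\rho M)-2/\kappa$.
\end{proof}

\section{Selecting a State Stably}\label{sec:select}

We next turn the existence of a light valid state into a choice of a valid
state that is insensitive to the addresses outside $F$. From here on, the
parameters are determined by $\kappa$ and $h$:
\begin{equation}\label{eq:params}
 \eta=\frac1{\kappa h},\qquad k=\kappa^5h,\qquad L=\kappa kh^2 .
\end{equation}
In this section, tables are restricted to the addresses of level at most
$h$, so there are finitely many. Let $\dist(O,O')$ be the number of these
addresses at which $O$ and $O'$ differ.

\begin{definition}[Selected state]
For a table $O$ and a set $F$ of addresses, put
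\[
 \varphi_{O,F}(\rho)
 =\min_{\tilde O\,:\ \tilde O=O\text{ on }F}
 \Bigl(\Tr(\rho M_{\tilde O})+\frac{\dist(O,\tilde O)}k\Bigr).
\]
The \emph{selected state} $\sigma_{O,F}$ is the $m$-qubit state that
maximizes $\varphi_{O,F}(\rho)+\eta S(\rho)$.
\end{definition}

The function $\varphi_{O,F}$ is a minimum of finitely many affine functions,
so it is continuous and concave. Since $S$ is continuous and strictly
concave, the maximizer exists and is unique.

A reduction may run the counterfeiter backwards, so we also fix a unitary
that prepares this state. On a flag qubit and two $m$-qubit registers,
define
\[
 \ket\bot=\ket0\ket{0^m}\ket{0^m},\qquad
 \ket{\sigma_{O,F}}=\ket1\otimes
 \sum_{w\in\bit^m}\bigl(\sqrt{\sigma_{O,F}}\ket w\bigr)\ket w .
\]
These unit vectors are orthogonal, and the second purifies $\sigma_{O,F}$.
They are exchanged by the reflection
\[
 W_{O,F}=I-\bigl(\ket\bot-\ket{\sigma_{O,F}}\bigr)
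 \bigl(\bra\bot-\bra{\sigma_{O,F}}\bigr).
\]

\begin{lemma}[Validity]\label{lem:valid}
For all $O$ and $F$, we have $\Tr(\sigma_{O,F}M_O)\ge v_O(F)-4/\kappa$.
\end{lemma}

\begin{lemma}[Stability]\label{lem:stable}
If $O$ and $O'$ agree on $F$ and $\dist(O,O')\le4$, then
$\|W_{O,F}-W_{O',F}\|\le6/\kappa$.
\end{lemma}

Stability holds for every $s$ and $F$, whether or not a valid state exists.
This is what lets us handle calls on inputs chosen by the reduction.

\subsection{Validity and Stability of the Selected State}

\begin{proof}[Proof of Lemma~\ref{lem:valid}]
The claim is trivial if there is no $F$-light state. Otherwise, let $\omega$
attain $v_O(F)$. Suppose that $\tilde O$ agrees with $O$ on $F$, and put
$d=\dist(O,\tilde O)$. By Lemma~\ref{lem:bbbv} and the AM--GM inequality,
\[
 \Tr(\omega M_O)-\Tr(\omega M_{\tilde O})
 \le2h\sqrt{\frac{3d}L}
 \le\frac dk+\frac{3kh^2}L=\frac dk+\frac3\kappa .
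\]
Hence $\varphi_{O,F}(\omega)\ge v_O(F)-3/\kappa$. Taking $\tilde O=O$ shows
that $\varphi_{O,F}(\rho)\le\Tr(\rho M_O)$ for every $\rho$. Entropies lie
in $[0,h]$, so the optimality of $\sigma_{O,F}$ gives
\[
 \Tr(\sigma_{O,F}M_O)\ge\varphi_{O,F}(\sigma_{O,F})
 \ge\varphi_{O,F}(\omega)-\eta h\ge v_O(F)-\frac4\kappa .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
Let $\Phi=\varphi_{O,F}+\eta S$ and $\Phi'=\varphi_{O',F}+\eta S$, with
maximizers $\sigma$ and $\sigma'$. Since $O$ and $O'$ agree on $F$, the two
minima range over the same tables $\tilde O$. The triangle inequality for
$\dist$ then gives
\begin{equation}\label{eq:close}
 |\Phi(\rho)-\Phi'(\rho)|\le4/k\qquad\text{for every state }\rho .
\end{equation}

Put $\mu=(\sigma+\sigma')/2$ and $\Delta=\|\sigma-\sigma'\|_1$. By Pinsker's
inequality,
\[
 S(\mu)-\frac{S(\sigma)+S(\sigma')}2
 =\frac{D(\sigma\|\mu)+D(\sigma'\|\mu)}2\ge\frac{\Delta^2}8 .
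\]
Using the optimality of $\sigma$ and the concavity of $\varphi_{O,F}$,
\[
 \Phi(\sigma)\ge\Phi(\mu)
 \ge\frac{\Phi(\sigma)+\Phi(\sigma')}2+\frac{\eta\Delta^2}8 .
\]
That is, $\Phi(\sigma)-\Phi(\sigma')\ge\eta\Delta^2/4$. By symmetry,
$\Phi'(\sigma')-\Phi'(\sigma)\ge\eta\Delta^2/4$. Adding these inequalities
and applying~\eqref{eq:close} yields $\eta\Delta^2/2\le8/k$. Since
$\eta k=\kappa^4$, we obtain $\Delta\le4/\kappa^2$.

The Powers--St{\o}rmer inequality now gives
\[
 \bigl\|\ket{\sigma_{O,F}}-\ket{\sigma_{O',F}}\bigr\|
 =\|\sqrt\sigma-\sqrt{\sigma'}\|_2\le2/\kappa .
\]
The two reflections are $I-\xi\xi^\dagger$ and $I-\xi'\xi'^\dagger$, where
$\|\xi\|=\|\xi'\|=\sqrt2$ and $\|\xi-\xi'\|\le2/\kappa$. Their difference
has norm at most $(\|\xi\|+\|\xi'\|)\|\xi-\xi'\|\le4\sqrt2/\kappa\le6/\kappa$.
\end{proof}

\section{Inversion with Tame Gates}\label{sec:tame}

The following definition isolates what queries and the selector have in
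common. We then bound the inversion probability of any circuit built from
such gates.

\begin{definition}[Tame gates]
A table-dependent unitary $U(O)$ is \emph{$(L,\varepsilon)$-tame at level
$n$} if it has the form
\[
 U(O)=\sum_\alpha\ket\alpha\!\bra\alpha\otimes U_\alpha(O),
\]
where each label $\alpha$ comes with a fixed set $F_\alpha$ of at most $L$
addresses, and the following holds. Whenever $O$ and $O'$ differ in at most
four addresses, all of level $n$ and none in $F_\alpha$, we have
$\|U_\alpha(O)-U_\alpha(O')\|\le\varepsilon$.
\end{definition}

A query gate is $(1,0)$-tame, with the address as its label. Tameness is
preserved by taking inverses, adding controls, and adding idle registers.

\begin{lemma}[Inversion bound]\label{lem:invert}
Fix $pk,y\in\bit^n$. Consider a circuit with a fixed initial state that
consists of table-independent unitaries and $q$ further gates, the $j$th of
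which is $(L,\varepsilon_j)$-tame at level $n$. For a random trapdoor
permutation $O$, the probability that the circuit outputs the $x$ with
$\ev(pk,x)=y$ is at most
\[
 2^{1-n}+4\sum_{j=1}^q\varepsilon_j+32q\sqrt{L/2^n}.
\]
\end{lemma}

\begin{proof}
Fix all levels of $O$ other than $n$. We pair $O$ with a table that has a
different trapdoor and preimage, and show that the two runs end in nearby
states.

\paragraph{The paired table.}
Let $sk=\key^{-1}(pk)$, and let $x$ satisfy $\ev(pk,x)=y$. Sample
$sk',x'\in\bit^n$ uniformly and independently of $O$. Obtain a trapdoor
permutation $O'$ by exchanging the values of $\key$ at $sk$ and $sk'$,
exchanging the values of $\ev(pk,\cdot)$ at $x$ and $x'$, and recomputing
$\inv$. Any secret key other than $sk$ and $sk'$ keeps its public key, which
is not $pk$, so its entry is unchanged. Thus $O$ and $O'$ agree outside
\[
 B=\{sk,\ sk',\ (pk,x),\ (pk,x')\}.
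\]
In $O'$, the trapdoor of $pk$ is $sk'$ and the preimage of $y$ is $x'$.
Hence the map $(O,sk',x')\mapsto(O',sk,x)$ is an involution on a finite set,
and it preserves the uniform distribution. In particular, $(sk,x)$ is
uniform and independent of $O'$.

\paragraph{The effect of one gate.}
Let $\ket{\psi_j}$ and $\ket{\psi'_j}$ be the states just before the $j$th
tame gate $U$, in the runs with $O$ and $O'$. Write
$\ket{\psi_j}=\sum_\alpha\ket\alpha\ket{\psi_{j,\alpha}}$ according to the
labels of that gate, and define
\[
 w_j(z)=\sum_{\alpha\,:\,z\in F_\alpha}\|\psi_{j,\alpha}\|^2 .
\]
Then $w_j(z)\le1$ and $\sum_zw_j(z)\le L$. Define $\psi'_{j,\alpha}$ and
$w'_j$ in the same way. Table-independent unitaries preserve the inner
product of the two runs. The $j$th tame gate changes it by at most
\begin{align*}
 \sum_\alpha\|U_\alpha(O)-U_\alpha(O')\|\,
 \|\psi_{j,\alpha}\|\,\|\psi'_{j,\alpha}\|
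 &\le\varepsilon_j+2\sum_{z\in B}\ \sum_{\alpha\,:\,z\in F_\alpha}
 \|\psi_{j,\alpha}\|\,\|\psi'_{j,\alpha}\|\\
 &\le\varepsilon_j+2\sum_{z\in B}\sqrt{w_j(z)w'_j(z)} .
\end{align*}
Here we used tameness for the labels with $F_\alpha\cap B=\emptyset$, the
trivial bound $2$ for the others, and Cauchy--Schwarz.

The function $w_j$ is determined by $O$. Given $O$, each of $sk'$ and
$(pk,x')$ is uniform over $2^n$ addresses. For these two choices of $z$,
Jensen's inequality gives $\E\sqrt{w_j(z)}\le\sqrt{L/2^n}$. For $z=sk$ and
$z=(pk,x)$, the same bound holds for $\E\sqrt{w'_j(z)}$, by conditioning on
$O'$. The final states $\ket\psi$ and $\ket{\psi'}$ therefore satisfy
\begin{equation}\label{eq:inner}
 \E\|\psi-\psi'\|^2\le2\,\E\bigl|1-\langle\psi|\psi'\rangle\bigr|
 \le2\sum_j\varepsilon_j+16q\sqrt{L/2^n}.
\end{equation}

\paragraph{The success probability.}
Let $\Pi_x$ project the output register onto $x$. Since $x$ is uniform given
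$O'$, we have $\E\|\Pi_x\psi'\|^2\le2^{-n}$. The lemma follows
from~\eqref{eq:inner} and
$\|\Pi_x\psi\|^2\le2\|\Pi_x\psi'\|^2+2\|\psi-\psi'\|^2$.
\end{proof}

\part{Separations}

\section{Separating Quantum Money from Trapdoor Permutations}

We now assemble the copier, establish the two parts of
Theorem~\ref{thm:copier}, and deduce Theorem~\ref{thm:main}. Fix $\Ver$ and
its polynomial $h=h(\lambda)$. Set
\[
 \kappa=2^{\lceil\log^2h\rceil},
\]
and let $\eta,k,L$ be as in~\eqref{eq:params}. Since $h>\lambda$, the
quantity $1/\kappa$ is negligible in $\lambda$.

Making the dependence on $s$ explicit, define the \emph{selector gate}
\[
 W^O_\lambda=\sum_{s,F}\ket{s,F}\!\bra{s,F}\otimes W_{O,s,F}.
\]
Here $F$ ranges over encodings of sets of at most $L$ addresses. An invalid
encoding is read as the empty set.

\algbox{$\Copier^O_\lambda(s,\rho)$:}{
\begin{enumerate}
\item Controlled on $s$, run $\Learn^O(s,\rho)$ with all randomness and
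measurements purified, and write its output $F$ to a work register.
\item Apply $W^O_\lambda$ to $(s,F)$ and a fresh register in the state
$\ket\bot$. Repeat with a second fresh register.
\item Output the first $m$-qubit part of each of these two registers.
\end{enumerate}}

This unitary consists of table-independent gates, $\poly(h,\kappa)$ queries,
and two selector gates. The sizes of its registers do not depend on $O$.

\subsection{The Copier Succeeds}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:copier}]
The register holding $F$ is used only as a control and is not output. The
output state is therefore $\E_F[\sigma_{O,F}\otimes\sigma_{O,F}]$, where $F$
is distributed as the output of $\Learn^O(s,\rho)$. By
Lemmas~\ref{lem:valid} and~\ref{lem:learn},
\begin{equation}\label{eq:copy}
 \E_F\Tr(\sigma_{O,F}M_O)\ge\E_F[v_O(F)]-\frac4\kappa
 \ge\Tr(\rho M_O)-\frac7\kappa .\qedhere
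\end{equation}
\end{proof}

\subsection{The Copier Does Not Help to Invert}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:copier}]
Let $R$ be a reduction. Choose a constant $c$ such that, for large $n$, the
circuit $R_n$ has at most $n^c$ oracle gates and uses only parameters
$\lambda\le n^c$. Expand each call to the copier or its inverse into its
gates.

For every $\lambda$ that occurs, $h(\lambda)\le\poly(n)$. Hence $\kappa$ and
$L$ are at most $2^{O(\log^2n)}$. The expanded circuit has $2^{O(\log^2n)}$
query gates, which are $(1,0)$-tame, and at most $2n^c$ selector gates.
Consider a selector gate with parameter $\lambda$.
\begin{itemize}
\item If $h(\lambda)<n$, the gate does not depend on any address of level
$n$. It is $(1,0)$-tame at that level.
\item If $h(\lambda)\ge n$, then $\kappa\ge2^{\log^2n}$. By
Lemma~\ref{lem:stable}, the gate is $(L,6\cdot2^{-\log^2n})$-tame at level
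$n$, where the label $(s,F)$ comes with the set $F$.
\end{itemize}
These are properties of the gates themselves, so they hold whatever the
reduction places in the work registers.

By Lemma~\ref{lem:invert}, for every fixed challenge $(pk,y)$, the success
probability of $R_n$ averaged over $O$ is at most
\[
 \nu(n)=2^{1-n}+48n^c\,2^{-\log^2n}+2^{O(\log^2n)-n/2},
\]
which is negligible. For every $O$ in the support of the distribution, the
challenge $(pk,y)$ is uniform. Hence the inversion probability $p_n(O)$
satisfies $\E_O[p_n(O)]\le\nu(n)$. Markov's inequality gives
$\Pr_O[p_n(O)>n^2\nu(n)]\le n^{-2}$. By the Borel--Cantelli lemma, with
probability $1$ we have $p_n(O)\le n^2\nu(n)$ for all large $n$. The same
argument applies when $pk=0^n$ and only $y$ is uniform.
\end{proof}

\subsection{The Non-Existence of Black-Box Constructions}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $(\Mint,\Ver)$ and $R$ form a fully black-box construction from
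trapdoor permutations. Let $\Copier$ be the copier for $\Ver$. For a
trapdoor permutation $O$, let $\gamma(\lambda)$ be the probability that an
honest banknote is accepted. By~\eqref{eq:copy} and Jensen's inequality,
both outputs of the copier are accepted with probability
\[
 \E\bigl[\Tr(\sigma_{O,F}M_O)^2\bigr]
 \ge\max\{0,\gamma-7/\kappa\}^2\ge\gamma^2-14/\kappa ,
\]
where the expectation is over minting and $F$. This is non-negligible by
correctness. So $\Copier^O$ breaks the scheme for every $O$, and
$R^{O,\Copier^O}$ must invert every $O$ with non-negligible probability.
This contradicts the second part of Theorem~\ref{thm:copier}.

For a construction from one-way functions or one-way permutations,
instantiate the primitive on length $n$ by $\ev(0^n,\cdot)$. The same
argument applies, using the second part of Theorem~\ref{thm:copier} with
$pk=0^n$.
\end{proof}

\begin{remark}
The proof never uses the efficiency of $\Mint$. It applies even if the
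banknote and the string $s$ depend arbitrarily on the entire table.
\end{remark}

\part{Applications}

\section{Applications to Other Unclonable Primitives}

We finish with the proof of Theorem~\ref{thm:apps}. As usual, the primitives
below have classical public keys and parameters, and their correctness error
is negligible. We recall each security requirement where we break it.

\begin{proof}[Proof of Theorem~\ref{thm:apps}]
In each case we give a polynomial-time public test $\Ver$ that the honest
state passes with probability $1-\negl(\lambda)$. By the first part of
Theorem~\ref{thm:copier}, each output of the copier for this test also
passes with probability $1-\negl(\lambda)$.

\paragraph{Quantum lightning~\cite{Zha21}.}
It should be hard to produce two states that verify with the same serial
number. Let $s$ contain the public parameters and a serial number, and let
the test check that the state verifies with that serial number. The
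adversary generates one state honestly and copies it. By a union bound, both
outputs pass with overwhelming probability.

\paragraph{Signature tokens~\cite{BS23} and one-shot
signatures~\cite{AGKZ20}.}
It should be hard to sign both $0$ and $1$ with one quantum signing key. Let
$s$ contain the verification key and any public parameters. The test picks a
uniform bit, signs it with the given state, and verifies the signature. The
adversary copies the signing key, which it generates itself in the one-shot
case. It signs $0$ with the first output and $1$ with the second. The two
outputs have the same marginal, so the two failure probabilities sum to
twice the probability that one output fails the test. This is negligible.

\paragraph{Unclonable decryption keys~\cite{GZ20}.}
It should be hard to split one quantum decryption key into two registers
that can both decrypt. Let $s$ be the public key. The test encrypts a
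uniform message from the challenge message space, decrypts with the given
state, and checks the result. The adversary copies the key and gives one
output to each decryptor. By a union bound, both decrypt correctly with
overwhelming probability, whether their ciphertexts are identical or
independent.

\medskip
Each of these adversaries makes polynomially many queries and one call to
the copier. Composing it with a reduction for the construction gives a
reduction in the sense of Section~\ref{sec:bb} with access to $O$ and
$\Copier^O$. This reduction would invert every $O$ with non-negligible
probability, contradicting the second part of Theorem~\ref{thm:copier}. For
one-way functions and permutations, we again use $\ev(0^n,\cdot)$.
\end{proof}

\end{document}
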